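# An $\mathbb E_5$ multiplication on $BP$ and an $\mathbb E_{2\rho+\sigma}$ multiplication on $BP\mathbf R$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Real Brown–Peterson spectrum $BP\mathbf R$ is an $\mathbb E_{2\rho+\sigma}$-algebra over $MU\mathbf R$, and that $BP$ is an $\mathbb E_5$-algebra over $MU$ at every prime. At the prime $2$, dimension five is optimal in both statements. We also construct $\mathbb E_{\rho+\sigma}$-$MU\mathbf R$-algebra forms of $BP\mathbf R\langle n\rangle$ for all $n$.

## 1. Introduction

Let $\sigma$ and $\rho=1+\sigma$ be the sign and regular representations of $C_2$. An $\mathbb E_n$-$MU$-algebra is an $\mathbb E_n$-algebra in $MU$-modules. For a $C_2$-representation $U$, an $\mathbb E_U$-$MU\mathbf R$-algebra is an algebra over the little $U$-discs operad in $MU\mathbf R$-modules, as in [QZ1].

### Previous results

D. Wilson [DW] constructed $BP\mathbf R$ as a cellular spectrum $\mathrm{Even}(S^0)$. He gave it a product in the homotopy category, and enough of a symmetric multiplication to define certain power operations. We strengthen this to a coherent multiplication. The best previous results in this direction are as follows.

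* Basterra and Mandell [BM] proved that $BP$ is an $\mathbb E_4$-ring retract of $MU_{(p)}$. This makes it an $\mathbb E_3$-$MU$-algebra.
* Quinn and Zhu proved that $BP\mathbf R$ is an $\mathbb E_\rho$-ring [QZ1], and then an $\mathbb E_{2\rho}$-ring [QZ2, Theorem 2.22]. They also announce the latter result in joint work with Carrick, Hill and Stewart.
* Hahn and D. Wilson [HW] constructed $\mathbb E_3$-$MU$-algebra forms of $BP\langle n\rangle$, and suggested an $\mathbb E_{\rho+\sigma}$ Real refinement [HW, Remark 1.0.14]. Quinn and Zhu obtained $\mathbb E_\sigma$ [QZ3].
* Lawson [La] and Senger [Se] proved that $BP$ is not an $\mathbb E_{2p^2+4}$-ring, and that there is no $\mathbb E_{2p+3}$-ring map $MU\to BP$. Lawson [La, §1.3] raised the question of which $\mathbb E_n$-$MU$-algebra structures $BP$ can carry.

### New results

**Theorem A.** *At every prime, $BP$ admits an $\mathbb E_5$-$MU$-algebra structure refining its usual homotopy ring structure.*

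**Theorem B.** *The $2$-local spectrum $BP\mathbf R$ admits an $\mathbb E_{2\rho+\sigma}$-$MU\mathbf R$-algebra structure.*

**Theorem C.** *At $p=2$, the spectrum $BP$ admits an $\mathbb E_n$-$MU$-algebra structure if and only if $n\le5$. Hence $BP\mathbf R$ admits no $\mathbb E_U$-$MU\mathbf R$-algebra structure with $\dim U>5$.*

**Theorem D.** *For each $n\ge0$ there is an $\mathbb E_{\rho+\sigma}$-$MU\mathbf R$-algebra form of $BP\mathbf R\langle n\rangle$. That is, there is a $2$-local, strongly even such algebra $E$ for which $\mathbb Z_{(2)}[\bar v_1,\dots,\bar v_n]\to\pi^{C_2}_{*\rho}E$ is an isomorphism.*

Theorems A and B are new even as statements about rings over the sphere. The upper bound in Theorem C is a short deduction from a computation of Lawson. We do not decide whether $BP$ is an $\mathbb E_6$-ring over the sphere, or whether Theorem A is optimal at odd primes. Unlike the construction in [DW], ours uses $MU\mathbf R$.

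### Method

We construct $BP$ as
$$MU_{(p)}[X']\otimes_{MU_{(p)}[X]}MU_{(p)}$$
along an $\mathbb E_6$-map, where $X$ and $X'$ are products of even spaces in the $\Omega$-spectrum of $MU$.

Several ingredients come from earlier work:

* building structured maps from the even cohomology of deloopings [CM];
* realizing quotients as generalized Thom spectra [BSS, QZ3, Cr];
* using the spaces of $MU$ as sources of structured maps [HRW, QZ2];
* computing with iterated bar constructions [BM, HW].

There are two new points. The auxiliary space $X'$ lets us match the numbers of generators and relations exactly. Proposition 4.1 then shows that the relations we cannot choose freely are automatically independent.

### Conventions

Fix a prime $p$. Write $k$ for $\mathbb F_p$ and for its Eilenberg–Mac Lane spectrum. Homology has coefficients in $k$ unless stated otherwise. Put $M=MU_{(p)}$ and $A[Z]=A\otimes\Sigma^\infty_+Z$. *Weight $d$* means degree $2d$. Since $\sigma$ is taken, we write $\delta$ for homology suspension.

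We use the theorems of Milnor and Quillen in the following form [Ra, §§3.1, 4.1]. We have $\pi_*M=\mathbb Z_{(p)}[x_1,x_2,\dots]$, with $x_d$ of weight $d$. The Hurewicz image of $x_d$ in $H_*M$ is indecomposable exactly when $d+1$ is not a power of $p$. There is a homotopy ring map $BP\to M$, and we may take $x_{p^j-1}$ to be the image of $v_j$.

## 2. Homology of deloopings

Call an infinite loop space $Z$ *polynomial* if it is simply connected and $H_*Z$ is a polynomial algebra of finite type on generators of even degree. Let $Q(Z)_d$ denote the indecomposables of $H_*Z$ in weight $d$.

**Lemma 2.1.** *Let $Z$ be polynomial. Then $H_*BZ$ is the exterior algebra on $\delta Q(Z)$. The algebra $H^*B^2Z$ is polynomial on even generators, and $\delta^2$ maps $Q(Z)$ isomorphically onto the primitives of $H_*B^2Z$.*

*Proof.* The bar spectral sequence is a spectral sequence of Hopf algebras. Its edge map in filtration one is $\delta$, and suspension classes are primitive.

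For $BZ$, the $E^2$-term is exterior on $\delta Q(Z)$. It is generated in filtration one, so the spectral sequence collapses. The leading term of a nonzero primitive of $H_*BZ$ is primitive, so all primitives have filtration one and odd degree. At $p=2$ this forces the primitive $(\delta x)^2$ to vanish. At odd primes it vanishes by commutativity. Thus $H_*BZ$ is exterior.

For $B^2Z$, the $E^2$-term is therefore the divided power coalgebra on $\delta^2Q(Z)$. It is even, so the spectral sequence collapses. Its dual is polynomial, and hence so is $H^*B^2Z$. Its primitives are the classes of filtration one, so the same leading term argument proves the last claim. ∎

For polynomial $Z$ we define three operators.

* The map $s:Q(Z)_d\to Q(B^2Z)_{d+1}$ is induced by $\delta^2$.
* The map $a:Q(Z)_d\to Q(Z)_{pd+p-1}$ is defined by $\delta^2(ax)=(\delta^2x)^p$.
* The Verschiebung $V:Q(B^2Z)_e\to Q(B^2Z)_{e/p}$ is dual to the $p$th power map on cohomology primitives. It is zero if $p\nmid e$.

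They are natural for infinite loop maps, so they respect the direct sum decompositions coming from products.

The operator $a$ is a Dyer–Lashof operation modulo decomposables. At $p=2$ it is $Q^{2d+2}$, whose Real form appears in the formula $Q^{2^j\rho}\bar\xi_j=\bar\xi_{j+1}$ of [DW].

**Lemma 2.2.** *Let $Z$ be polynomial.*

1. *We have $\ker V=\operatorname{im}s$ in $Q(B^2Z)$.*
2. *If $B^2Z$ is also polynomial, then $a$ is injective on $Q(Z)$, and $\ker s=\operatorname{im}a$.*

*Proof.* In a connected commutative Hopf algebra over $k$, every decomposable primitive is a $p$th power [MM, Proposition 4.21]. If the algebra is polynomial, its tensor square is reduced, so the $p$th root is unique and primitive. Applying this to $H_*B^2Z$ proves (2). Applying it to $H^*B^2Z$ and dualizing proves (1). ∎

We also need naturality for maps that do not come from maps of spaces.

**Lemma 2.3.** *Suppose that $Y,Z,B^2Y,B^2Z$ are polynomial. A map $\varphi:k[Y]\to k[Z]$ of $\mathbb E_5$-$k$-algebras induces maps $\varphi_0:Q(Y)\to Q(Z)$ and $\varphi_1:Q(B^2Y)\to Q(B^2Z)$ satisfying*
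$$\varphi_1s=s\varphi_0,\qquad \varphi_0a=a\varphi_0,\qquad \varphi_1a=a\varphi_1,\qquad \varphi_1V=V\varphi_1 .$$

*Proof.* The augmentations are the $0$-truncations, so $\varphi$ preserves them. The functor $\mathrm{Bar}(A)=k\otimes_Ak$ takes augmented $\mathbb E_j$-$k$-algebras to augmented $\mathbb E_{j-1}$-$k$-algebras [Lu, §5.2]. It takes $k[Y]$ to $k[BY]$, and suspension is natural in $A$. We therefore obtain ring maps $H_*B^jY\to H_*B^jZ$ for $0\le j\le4$ that commute with $\delta$. This gives the first three identities.

The coproduct
$$k\otimes_AA\otimes_Ak\longrightarrow k\otimes_Ak\otimes_Ak\simeq \mathrm{Bar}(A)\otimes_k\mathrm{Bar}(A)$$
is also natural in $A$. For $A=k[G]$ it comes from a map $BG\to BG\times BG$ whose two components are the identity, that is, from the diagonal. So $H_*B^2Y\to H_*B^2Z$ is a map of Hopf algebras. This gives the last identity. ∎

**Lemma 2.4.** *The spaces $BU$ and $B^2BU\simeq BSU$ are polynomial. If $e$ is not a power of $p$, then $a$ is injective on $Q(BSU)_e$.*

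*Proof.* The homology rings are classically polynomial, with one generator in each weight $\ge1$ and $\ge2$ respectively.

Write $e=p^rm$ with $p\nmid m$ and $m>1$. The primitive Newton class $N_e\in H^{2e}BU$ equals $N_m^{p^r}$, and $N_m\equiv\pm mc_m$ modulo decomposables. So $N_e$ has nonzero image in $H^*BSU=k[c_2,c_3,\dots]$.

Dually, the infinite loop map $BSU\to BU$ induces an isomorphism $Q(BSU)_e\to Q(BU)_e$. It commutes with $a$, and $a$ is injective on $Q(BU)$ by Lemma 2.2. ∎

## 3. Quotients by Wilson spaces

By a *Wilson space* we mean a space
$$X=\Omega^\infty\bigoplus_{m\ge1}(\Sigma^{2m}MU)^{\oplus r_m},\qquad 0\le r_m<\infty .$$
By W. S. Wilson's theorem [SW, RW], the integral homology of $X$ is free, even and of finite type, and $X$ is polynomial. The space $B^2X$ is again a Wilson space, so all of Lemma 2.2 applies to every $B^{2j}X$. Moreover, Lemma 2.1 gives
$$\ker\big(\delta^{2n}:Q(X)\to H_*B^{2n}X\big)=\ker s^{n-1}.\tag{1}$$

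**Lemma 3.1.** *For any set $S$ of positive integers there are Wilson spaces $X,X'$ with*
$$\dim Q(X)_d-\dim Q(X')_d=\begin{cases}1&d\in S,\\0&d\notin S.\end{cases}$$

*Proof.* The Poincaré series of $Q(\Omega^\infty\Sigma^{2m}MU)$, graded by weight, has the form $P_m(t)=t^m+(\text{higher terms})$. Hence $\sum_{d\in S}t^d=\sum_m n_mP_m(t)$ for some integers $n_m$. Take $r_m=\max(n_m,0)$ for $X$ and $r_m=\max(-n_m,0)$ for $X'$. ∎

If $\pi_*A$ is a polynomial $\mathbb Z_{(p)}$-algebra of finite type on generators of positive weight, let $I(A)$ denote the indecomposables of the $k$-algebra $(\pi_*A)/p$. By Nakayama's lemma, any homogeneous lift of a basis of $I(A)$ is a set of polynomial generators.

For a Wilson space $X$, the Atiyah–Hirzebruch spectral sequence collapses. So
$$\pi_*M[X]=(\pi_*M)[y_1,y_2,\dots],$$
where the $y_i\in\widetilde M_*X$ lift polynomial generators of $H_*X$. Thus
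$$I(M[X])=I(M)\oplus Q(X).$$
The two projections are induced by $M[X]\to M$ and $M[X]\to k[X]$.

Fix Wilson spaces $X,X'$ and put $R=M[X']$. This is an $\mathbb E_\infty$-ring with even homotopy groups. Let $sl_1R$ be the connected cover of its spectrum of units, and define the abelian group
$$\Gamma_n=[\Sigma^\infty B^{2n}X,\ \Sigma^{2n}sl_1R].$$
An element $f\in\Gamma_n$ loops to an $\mathbb E_{2n}$-map $X\to SL_1R$. By adjunction it gives an $\mathbb E_{2n}$-ring map $\mathbb S[X]\to R$, and hence an $\mathbb E_{2n}$-$M$-algebra map $f:M[X]\to R$. Let
$$\psi(f):Q(X)\subset I(M[X])\longrightarrow I(R)$$
be the induced map. Using $f$ and the augmentation, form
$$C_f=R\otimes_{M[X]}M .$$
This is an $\mathbb E_{2n-1}$-$M$-algebra. Indeed, $\mathbb E_{2n}$-algebras are $\mathbb E_1$-algebras in $\mathbb E_{2n-1}$-algebras, and geometric realizations of algebras are computed on underlying modules [Lu, 5.1.2.2, 3.2.3.1].

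**Lemma 3.2.** *If $\psi(f)$ is injective, then the $f(y_i)$ form a regular sequence in $\pi_*R$. Moreover $\pi_*C_f=\pi_*R/(f(y_1),f(y_2),\dots)$ is polynomial, and $I(C_f)=\operatorname{coker}\psi(f)$.*

*Proof.* The $f(y_i)$ are linearly independent in $I(R)$, so they are part of a set of polynomial generators. The $E^2$-term of the Künneth spectral sequence is their Koszul homology, which is concentrated in homological degree zero. ∎

Say that $g\in\Gamma_n$ has *filtration $\ge d$* if it lifts to $\Sigma^{2n}\tau_{\ge2d}sl_1R$.

**Lemma 3.3.**

1. *We have $\psi(f+g)=\psi(f)+\psi(g)$.*
2. *If $g$ has filtration $\ge d$, then $\psi(g)$ vanishes in weights $<d$.*
3. *Every linear map $\lambda:Q(X)_d\to I(R)_d$ that vanishes on $\ker s^{n-1}$ is the weight $d$ part of $\psi(g)$ for some $g$ of filtration $\ge d$.*
4. *Given $g_d$ of filtration $\ge d$ for each $d\ge1$, there is $f\in\Gamma_n$ with $\psi(f)=\sum_d\psi(g_d)$.*

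*Proof.* (1) Addition in $\Gamma_n$ gives the pointwise product of maps $X\to SL_1R$, and hence convolution of maps $M_*X\to\pi_*R$. For $y\in\widetilde M_*X$ we have $\Delta y=y\otimes1+1\otimes y+\sum y'\otimes y''$ with $y',y''\in\widetilde M_*X$. The terms $f(y')g(y'')$ are decomposable.

(2) Put $G=\Omega^\infty\tau_{\ge2d}sl_1R$. The map $\widetilde M_*X\to\pi_*R$ factors through $\widetilde M_*G$, which vanishes in degrees below $2d$.

(3) By equation (1), we can write $\lambda=\lambda'\delta^{2n}$ for a linear map $\lambda':H_{2d+2n}B^{2n}X\to I(R)_d$. The integral homology is free, so $\lambda'$ lifts to a homomorphism
$$c:H_{2d+2n}(B^{2n}X;\mathbb Z)\to\pi_{2d}R .$$
Regard $c$ as a map from $\Sigma^\infty B^{2n}X$ to the bottom Postnikov stage of $\Sigma^{2n}\tau_{\ge2d}sl_1R$. The obstructions to lifting it up the Postnikov tower lie in the groups $H^{2e+2n+1}(B^{2n}X;\pi_{2e}R)$, which vanish. Let $g$ be a lift.

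The looped map $X\to G$ induces $c\delta^{2n}$ on $H_{2d}(-;\mathbb Z)$, up to a universal sign. Also, the map
$$\pi_{2d}R\cong H_{2d}(G;\mathbb Z)\cong\widetilde M_{2d}G\to\pi_{2d}R$$
is the identity. So $\psi(\pm g)=\lambda$ in weight $d$.

(4) Lifts of the $g_d$ define a map to $\prod_d\Sigma^{2n}\tau_{\ge2d}sl_1R$. This product is also the direct sum, because the connectivities tend to infinity. Summing the components gives $f\in\Gamma_n$ such that $f-(g_1+\dots+g_d)$ has filtration $\ge d+1$ for every $d$. Now apply parts (1) and (2). ∎

## 4. Proof of Theorem A

Take $n=3$. Let $S$ be the set of $d\ge1$ such that $d+1$ is not a power of $p$, and choose $X,X'$ as in Lemma 3.1.

Put $Z=BU\times X'$. The multiplicative Thom isomorphism [ACB, Proposition 3.16] gives an equivalence $k\otimes R\simeq k[Z]$ of $\mathbb E_\infty$-$k$-algebras. Write $Q(Z)=K\oplus L$, where
$$K=\bigoplus_{d\in S}Q(BU)_d\oplus Q(X'),\qquad L=\bigoplus_{j\ge1}Q(BU)_{p^j-1}.$$
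Then $\dim K_d=\dim Q(X)_d$ for all $d$. Since $(pd+p-1)+1=p(d+1)$, the operator $a$ preserves both $K$ and $L$.

Consider the Hurewicz map
$$h:I(R)=I(M)\oplus Q(X')\longrightarrow Q(BU)\oplus Q(X')=Q(Z).$$
It respects the summands. It is the identity on $Q(X')$: the Hurewicz image of $y\in\widetilde M_*X'$ lies in $H_*M\otimes\widetilde H_*X'$, and its component in $H_0M\otimes\widetilde H_*X'$ is the reduction of $y$. By Milnor's theorem,
$$\operatorname{im}h=K,\qquad \ker h=k\{v_1,v_2,\dots\}.\tag{2}$$

An element $f\in\Gamma_3$ gives an $\mathbb E_6$-$k$-algebra map $k[X]\to k\otimes R\simeq k[Z]$. Lemma 2.3 applies to it and gives maps $\varphi_0,\varphi_1$. The Hurewicz map of $M[X]$ is likewise the identity on $Q(X)$, so naturality gives
$$\varphi_0=h\,\psi(f):Q(X)\to K .$$

Lemma 3.3 lets us change $\varphi_0$ in a given weight, but not on $\ker s^2$. The next proposition shows that no change is needed there.

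**Proposition 4.1.** *Suppose that $\varphi_0:Q(X)_e\to K_e$ is bijective for all $e<d$. Then $\varphi_0$ is injective on $(\ker s^2)_d$.*

*Proof.* We have $Q(B^2Z)=Q(BSU)\oplus Q(B^2X')$. Put
$$N=\bigoplus_{j\ge1}Q(BSU)_{p^j}\subset Q(B^2Z).$$
This subspace has three properties.

* (i) The kernel of $a$ on $Q(B^2Z)$ lies in $N$. This follows from Lemma 2.4 and from Lemma 2.2(2) for $B^2X'$.
* (ii) We have $VN\subset N$, because $V$ divides weights by $p$ and $Q(BSU)_1=0$.
* (iii) We have $sK\cap N=0$, because $s$ raises weights by one and respects the summands.

Let $x\in Q(X)_d$ satisfy $s^2x=0$ and $\varphi_0x=0$. By Lemma 2.2(2) for $B^2X$, we can write $sx=ay$, where $y\in Q(B^2X)$ is homogeneous of weight at most $d$. Then
$$a\varphi_1y=\varphi_1sx=s\varphi_0x=0,$$
so $\varphi_1y\in N$ by (i).

We claim that $y=0$. Suppose not, and choose $r\ge0$ with $V^ry\ne0$ and $V^{r+1}y=0$. By Lemma 2.2(1), we have $V^ry=sw$ for some $w\in Q(X)$ of weight less than $d$. By (ii) and (iii),
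$$s\varphi_0w=V^r\varphi_1y\in sK\cap N=0 .$$
Lemma 2.2(2) for $Z$ now gives $\varphi_0w=au$ for some $u\in Q(Z)$.

The operator $a$ is injective on $Q(Z)$ and preserves $K$ and $L$. Since $au\in K$, we get $u\in K$. The weight of $u$ is less than $d$, so $u=\varphi_0u'$ for some $u'\in Q(X)$. Then $\varphi_0(w-au')=0$, and the hypothesis gives $w=au'$. Hence $V^ry=sau'=0$. This is a contradiction, and the claim follows.

Thus $sx=0$, so $x=az$ for some $z$ of weight less than $d$. We have $a\varphi_0z=\varphi_0x=0$. Therefore $\varphi_0z=0$, so $z=0$ and $x=0$. ∎

*Proof of Theorem A.* We choose $g_d\in\Gamma_3$ of filtration $\ge d$ inductively, so that $h\psi(g_1+\dots+g_d):Q(X)\to K$ is bijective in weights $\le d$.

Suppose that $g_1,\dots,g_{d-1}$ are chosen, and put $\varphi_0=h\psi(g_1+\dots+g_{d-1})$. By Proposition 4.1 and the equality of dimensions, there is a linear bijection $\beta:Q(X)_d\to K_d$ that agrees with $\varphi_0$ on $\ker s^2$. Compose $\beta-\varphi_0$ with a linear section of $h:I(R)_d\to K_d$. Lemma 3.3(3) realizes this composite by an element $g_d$, and Lemma 3.3(1),(2) complete the inductive step.

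By Lemma 3.3(4), there is $f\in\Gamma_3$ such that $h\psi(f):Q(X)\to K$ is bijective. By equation (2), the map $\psi(f)$ is injective and its image is complementary to $k\{v_1,v_2,\dots\}$. Lemma 3.2 gives
$$\pi_*C_f=\mathbb Z_{(p)}[v_1,v_2,\dots].$$
So the homotopy ring map $BP\to M\to C_f$ is an equivalence, and $C_f$ is an $\mathbb E_5$-$M$-algebra. ∎

## 5. The upper bound and truncated quotients

From now on $p=2$. Let $T$ be the $\mathbb E_\infty$-$k$-algebra $k\otimes_Mk$, and put $x_0=2$. We also write $\delta$ for the edge map from $\mathrm{Tor}_1$ in a Künneth spectral sequence. We use two published computations.

* **[HW, Lemma 2.4.1].** The ring $\pi_*T$ is exterior on the classes $\delta x_d$ for $d\ge0$, which have degree $2d+1$. Moreover $Q^{2d+2}\delta x_d\equiv\delta x_{2d+1}$ modulo decomposables.
* **[La, Corollary 4.4.6].** In $\pi_*T$ we have $Q^{10}\delta x_2=\delta x_7$. In particular, $Q^{10}$ is nonzero on $\pi_5T\cong k$.

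*Proof of Theorem C.* Existence is Theorem A. Suppose that $E$ is an $\mathbb E_6$-$MU$-algebra with underlying spectrum $BP$.

The composite $BP\to M\to E$ is an isomorphism on $\pi_0$. It is therefore an equivalence, since $H^*BP$ is of finite type and cyclic over the Steenrod algebra. After changing generators, we have
$$\pi_*E=\pi_*M/(x_d: d+1\text{ is not a power of }2).$$

The Künneth spectral sequence for $k\otimes_ME$ has $E^2$-term exterior on the corresponding classes $\delta x_d$. Their degrees are $5,9,11,13,17,\dots$. No sum of distinct such degrees equals $15$, so $\pi_{15}(k\otimes_ME)=0$. The class $\delta x_2$ has filtration one, so it is a permanent cycle.

The map $E\to\tau_{\le0}E\to k$ induces a map $k\otimes_ME\to T$ of $\mathbb E_6$-$k$-algebras. By the previous paragraph, this map is surjective on $\pi_5$.

On classes of degree $5$, the operation $Q^{10}$ is defined and natural for $\mathbb E_6$-$k$-algebras. Indeed, $\mathbb E_6(2)\simeq S^5$, and the operation comes from the top homology class of $S^5_+\wedge_{\Sigma_2}(S^5\wedge S^5)$. Hence $Q^{10}$ vanishes on $\pi_5T$, contradicting Lawson's computation.

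The Real statement follows by passing to underlying spectra. ∎

**Proposition 5.1.** *Let $S$ be a set of positive integers closed under $d\mapsto2d+1$, and choose $X,X'$ as in Lemma 3.1. There is $f\in\Gamma_2$ such that $\psi(f)$ is injective and $\pi_*C_f=\mathbb Z_{(2)}[x_d:d\ge1,\ d\notin S]$.*

*Proof.* For a Wilson space $Y$, put
$$T(Y)=k\otimes_{M[Y]}k\simeq T\otimes_kk[BY].$$
The maps $M[Y]\to M$ and $M[Y]\to k[Y]$ induce the projections to $T$ and $k[BY]$. By the description of $\pi_*T$ and Lemma 2.1, the map $\delta$ identifies $I(M[Y])_d$ with the indecomposables of $\pi_*T(Y)$ in degree $2d+1$, for $d\ge1$.

By the Cartan formula, $Q^{2d+2}$ therefore defines an operator
$$a:I(M[Y])_d\to I(M[Y])_{2d+1},$$
and this operator respects the decomposition $I(M)\oplus Q(Y)$. On $I(M)$ it sends $x_d$ to $x_{2d+1}$. On $Q(Y)$ it is the operator of §2, since
$$\delta Q^{2d+2}\delta x=Q^{2d+2}\delta^2x=(\delta^2x)^2.$$
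In particular, it is injective.

An element $f\in\Gamma_2$ induces an $\mathbb E_3$-$k$-algebra map $T(X)\to T(X')$. The operation $Q^{2d+2}$ on degree $2d+1$ is already natural for $\mathbb E_2$-maps. So $\psi(f)$ commutes with $a$.

Put $J=k\{x_d:d\in S\}\oplus Q(X')\subset I(R)$. This subspace is stable under $a$, and $\dim J_d=\dim Q(X)_d$.

Suppose that $\psi(f)$ maps $Q(X)_e$ bijectively onto $J_e$ for all $e<d$. Then it maps $(\ker s)_d=(\operatorname{im}a)_d$ injectively into $J_d$. Extend this injection to a bijection $\beta:Q(X)_d\to J_d$, and apply Lemma 3.3(3) to $\beta-\psi(f)$. This corrects $f$ in weight $d$ without changing lower weights.

By induction and Lemma 3.3(4), there is $f$ for which $\psi(f)$ is injective with image $J$. Now apply Lemma 3.2. ∎

## 6. Real structures

A $C_2$-spectrum $E$ is *strongly even* if, for every $j\in\mathbb Z$, the Mackey functor $\underline\pi_{j\rho-1}E$ vanishes and restriction $\pi^{C_2}_{j\rho}E\to\pi^e_{2j}E$ is bijective. We use the following results.

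* **(R1)** [HM, Lemma 3.4]. A map of strongly even spectra that is an underlying equivalence is an equivalence.
* **(R2)** [HK, HHR]. The spectrum $MU\mathbf R$ is a $C_2$-$\mathbb E_\infty$-ring. Its odd slices vanish, and its $2j$-slice is a sum of copies of the strongly even spectrum $\Sigma^{j\rho}H\underline{\mathbb Z}$. The spectrum $BP\mathbf R$ is a retract of $M_{\mathbf R}:=MU\mathbf R_{(2)}$, refining Quillen's splitting.
* **(R3)** [HH, Theorem 2]. The $H\underline{\mathbb Z}$-module $H\underline{\mathbb Z}[\Omega^\infty\Sigma^{m\rho}MU\mathbf R]$ is a sum of modules of the form $\Sigma^{j\rho}H\underline{\mathbb Z}$.
* **(R4)** [QZ1, Theorem E, with trivial twist]. Let $E$ be a strongly even $C_2$-$\mathbb E_\infty$-ring. Let $Y$ be an $n\rho$-fold loop space such that $H\underline{\mathbb Z}[B^{n\rho}Y]$ is a sum of modules $\Sigma^{j\rho}H\underline{\mathbb Z}$ with $j\ge0$, each $j$ occurring finitely often. Then every $\mathbb E_{2n}$-ring map $\mathbb S[Y^e]\to E^e$ of underlying spectra lifts to an $\mathbb E_{n\rho}$-ring map $\mathbb S[Y]\to E$.

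The theorem cited in (R4) also assumes that some $\mathbb E_{n\rho}$-map $\mathbb S[Y]\to E$ exists. For the trivial twist, the augmentation supplies one.

**Lemma 6.1.** *Let $E'\to E\to E''$ be a cofiber sequence of $C_2$-spectra, with $E'$ strongly even.*

1. *If $E''$ is strongly even, then so is $E$.*
2. *If $E$ is strongly even and $\pi^e_*E'\to\pi^e_*E$ is injective, then $E''$ is strongly even.*

*Proof.* In case (1), the vanishing of $\underline\pi_{j\rho-1}E$ is immediate.

In case (2), the cofiber sequence $C_{2+}\to S^0\to S^\sigma$ gives an exact sequence
$$\pi^{C_2}_{(j-1)\rho}E'\xrightarrow{\ \cong\ }\pi^e_{2j-2}E'\to\pi^{C_2}_{j\rho-2}E'\to\pi^{C_2}_{(j-1)\rho-1}E'=0 .$$
So $\pi^{C_2}_{j\rho-2}E'=0$, and hence $\pi^{C_2}_{j\rho-1}E''=0$. The odd underlying homotopy groups of $E''$ vanish by the injectivity assumption.

In both cases, restriction maps the right exact sequence of groups $\pi^{C_2}_{j\rho}$ to the short exact sequence of groups $\pi^e_{2j}$. Two of the three restriction maps are bijective, so the third is as well. ∎

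**Proposition 6.2.** *Let $f\in\Gamma_n$ with $\psi(f)$ injective. Then $C_f$ underlies a strongly even $\mathbb E_{n\rho-1}$-$M_{\mathbf R}$-algebra.*

*Proof.* Replace each $\Sigma^{2m}MU$ by $\Sigma^{m\rho}MU\mathbf R$ in the definitions of $X$ and $X'$. This gives genuine equivariant infinite loop spaces $X_{\mathbf R}$ and $X'_{\mathbf R}$.

The suspension spectrum of a weak product is the sum of the finite smash products of its factors. So (R3) shows that the $H\underline{\mathbb Z}$-homology of each of $X_{\mathbf R}$, $X'_{\mathbf R}$ and $B^{n\rho}X_{\mathbf R}$ is a sum of modules $\Sigma^{j\rho}H\underline{\mathbb Z}$. The underlying homology shows that $j\ge0$ and that each $j$ occurs finitely often.

Put $A=M_{\mathbf R}[X_{\mathbf R}]$ and $R_{\mathbf R}=M_{\mathbf R}[X'_{\mathbf R}]$. We claim that these $C_2$-$\mathbb E_\infty$-rings are strongly even. If $M_{\mathbf R}$ is replaced by a finite stage of its slice tower, this follows from (R2) and Lemma 6.1(1). The connectivities of the slice covers tend to infinity, so each homotopy Mackey functor is computed at a finite stage. This proves the claim.

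By (R4) and extension of scalars, $f$ lifts to an $\mathbb E_{n\rho}$-$M_{\mathbf R}$-algebra map $A\to R_{\mathbf R}$. Define
$$C=R_{\mathbf R}\otimes_AM_{\mathbf R}.$$
The splitting $n\rho=1+(n\rho-1)$ makes every $\mathbb E_{n\rho}$-algebra an $\mathbb E_1$-algebra in $\mathbb E_{n\rho-1}$-algebras, and we form the bar construction there. Tensor products and norms preserve sifted colimits, so its realization is computed on underlying modules. Thus $C$ is an $\mathbb E_{n\rho-1}$-$M_{\mathbf R}$-algebra with underlying algebra $C_f$.

It remains to show that $C$ is strongly even. Each $y_i$ lifts uniquely to a class $\bar y_i\in\pi^{C_2}_{*\rho}A$, and this class maps to zero in $M_{\mathbf R}$. So the augmentation extends to $A$-module maps $A/\bar y_i\to M_{\mathbf R}$. Multiplying these maps gives
$$\operatorname*{colim}_r\ A/\bar y_1\otimes_A\dots\otimes_AA/\bar y_r\longrightarrow M_{\mathbf R}.$$
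The $y_i$ form a regular sequence generating the augmentation ideal. Hence this map is an underlying equivalence, and its source is strongly even by Lemma 6.1(2). By (R1), it is an equivalence.

Consequently, $C$ is the colimit of the successive cofibers of $\bar y_1,\bar y_2,\dots$ acting on $R_{\mathbf R}$. The underlying classes $f(y_i)$ form a regular sequence by Lemma 3.2. So every stage is strongly even by Lemma 6.1(2), and so is $C$. ∎

*Proof of Theorem B.* Apply Proposition 6.2 to the element $f\in\Gamma_3$ constructed in §4. We obtain a strongly even $M_{\mathbf R}$-algebra $C$ over the operad $\mathbb E_{3\rho-1}=\mathbb E_{2\rho+\sigma}$. The composite $BP\mathbf R\to M_{\mathbf R}\to C$ is an underlying equivalence of strongly even spectra. By (R1), it is an equivalence. ∎

*Proof of Theorem D.* The complement $S$ of $\{2^j-1:1\le j\le n\}$ in the positive integers is closed under $d\mapsto 2d+1$. Propositions 5.1 and 6.2 give a strongly even $M_{\mathbf R}$-algebra over $\mathbb E_{2\rho-1}=\mathbb E_{\rho+\sigma}$ whose underlying homotopy ring is $\mathbb Z_{(2)}[v_1,\dots,v_n]$. Strong evenness identifies this ring with $\pi^{C_2}_{*\rho}$, with $\bar v_j$ corresponding to $v_j$. ∎
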